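\documentclass[12pt]{article}

\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setenumerate[1]{label=(\textup{\alph*})}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bcl}{\mathcal{B}}
\newcommand{\jcl}{\mathcal{J}}
\newcommand{\pcl}{\mathcal{P}}
\newcommand{\scl}{\mathcal{S}}
\newcommand{\wcl}{\mathcal{W}}
\newcommand{\dd}{\,\mathrm{d}}

\title{A scaling limit and a strong law for the favourite sites of simple random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe how the most visited site of simple random walk on $\Z$ moves. If the maximal local time is $r$, this site is renewed while the maximum grows by an amount of order $r/(\log r)^2$. On that scale, the logarithm of its displacement converges to a functional of a Poisson system of labelled Brownian particles. With this limit we answer a question of Erd\H{o}s and R\'ev\'esz on the number $\alpha(n)$ of sites that have been most visited at some time up to $n$: the ratio $\alpha(n)/(\log n)^3$ converges almost surely to a positive constant, which we express through the particle system. The starting point is the argmax argument for processes with stationary increments from \cite{AH26}.
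\end{abstract}

\textbf{Math subject classification (2020):} 60G50, 60J55 (primary); 60F15, 60G15, 60G70 (secondary)

\allowdisplaybreaks

\section{Introduction}

A site is a favourite of a random walk if no other site has been visited more often. This is a persistence event: the local time profile, seen from the site, has to stay below its value at the site. Much is known about where the favourite site lies and about how many sites can be favourites at once. Less is known about its motion, which involves a whole family of strongly dependent persistence events. In this work we ask how quickly the favourite site is renewed, how far it moves, and how many different sites take this role in the long run.

The subject was initiated in \cite{ER84,BG85}. The problems of Erd\H{o}s and R\'ev\'esz \cite{ER84,ER87} are collected in the book \cite[pp.\ 130--131]{Rev90} and discussed in the survey \cite{ST00}.

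\paragraph*{\textit{Our framework.}} Let $(S_n)_{n\geq0}$ be simple symmetric random walk on $\Z$ with $S_0=0$. We write
\[
\xi(x,n):=\#\{0\leq k\leq n:S_k=x\},\qquad \xi^*(n):=\max_{x\in\Z}\xi(x,n),
\]
and call $x$ a \emph{favourite site} at time $n$ if $\xi(x,n)=\xi^*(n)$. Let
\[
\alpha(n):=\#\{x\in\Z: x\text{ is a favourite site at some time }k\leq n\}.
\]
Bass and Griffin \cite{BG85} proved that favourite sites escape to infinity a.s., so $\alpha(n)\to\infty$. Erd\H{o}s and R\'ev\'esz guessed that $\alpha(n)$ is bounded by a power of $\log n$ and asked for its limit behaviour.

It is convenient to measure time by the maximal local time. For an integer $r\geq1$, the \emph{leader at level $r$}, denoted by $x_r$, is the first site to be visited $r$ times. It is the only favourite site at the moment when this happens.

The limit object is the following particle system. Take a Poisson process of triples $(z,v,W)$ with intensity
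\[
\sqrt{2/\pi}\,\dd z\dd v\,\PP(\mathrm{d}W),\qquad z>0,\quad v\in[0,1],
\]
where $W$ is a standard Brownian motion. Each triple is a particle with \emph{label} $v$ and position $z-W(t)$ at time $t$. The number of particles in $(-\infty,0)$ at time $t$ is Poisson with mean $\sqrt t/\pi$. Let $U(t)$ be the largest label among them, and $U(t):=0$ if there is none. For $t_1,\ldots,t_K>0$ and $u_1,\ldots,u_K\in[0,1)$ we have
\begin{equation}\label{eq_U}
\PP\big(U(t_i)\leq u_i\ \forall i\big)=\exp\Big(-\sqrt{2/\pi}\int_0^1\mu(v)\dd v\Big),\qquad
\mu(v):=\EE\Big[0\vee\max_{i:\,u_i\leq v}W(t_i)\Big].
\end{equation}

\paragraph*{\textit{Main results.}} Our first result identifies $U$ as the scaling limit of the logarithmic displacement of the leader.

\begin{thm}\label{thm_limit}
Let $0<t_1<\ldots<t_K$ and $u_1,\ldots,u_K\in[0,1)$. Let $s_i=s_i(r)$ be integers with $s_i(\log r)^2/r\to t_i$. Then
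\[
\lim_{r\to\infty}\PP\big(|x_{r+s_i}-x_r|<r^{u_i}\ \forall i\big)=\PP\big(U(t_i)\leq u_i\ \forall i\big).
\]
In particular, if $s(\log r)^2/r\to t>0$, then
\[
\PP(x_{r+s}=x_r)\to e^{-\sqrt t/\pi}\qquad\text{and}\qquad \PP(|x_{r+s}-x_r|<r^u)\to e^{-(1-u)\sqrt t/\pi},\quad 0\leq u<1.
\]
\end{thm}

Informally, the leader has competitors on about $\log r$ distance scales. The dangerous ones are those whose deficit is smaller than usual by a factor $1/\log r$. A particle stands for such a competitor: its position is the rescaled deficit and its label is the exponent of the distance.

Our second result answers the question on $\alpha(n)$.

\begin{thm}\label{thm_strongLaw}
The limit
\begin{equation}\label{eq_kappa}
\kappa:=\lim_{h\searrow0}\frac1h\,\PP\big(U(kh)>0\text{ for all }k=1,2,\ldots\big)
\end{equation}
exists and lies in $(0,\infty)$, and
\[
\lim_{n\to\infty}\frac{\alpha(n)}{(\log n)^3}=\frac{\kappa}{24}\qquad\text{a.s.}
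\]
\end{thm}

Erd\H{o}s and R\'ev\'esz also asked whether the favourite can leave a site and later come back to it. Theorem~\ref{thm_limit} gives a quantitative answer.

\begin{cor}\label{cor_return}
Let $u<1$. Almost surely there are infinitely many $r$ for which one can find $r<r'<r''<2r$ with $|x_{r'}-x_r|\geq r^u$ and $x_{r''}=x_r$.
\end{cor}

The proofs rest on the idea by which Aurzada and Helmer \cite{AH26}, building on \cite{SS13,Mol99}, treat the persistence of fractional L\'evy fields. For a process with stationary increments, the translates of the event that the extremum lies at a given place are equally likely and disjoint. This controls the law of the argmax and hence the persistence probability, and the result is then carried over to other processes by comparison. We attach a further event to the translates, which also controls the shape of the process around its extremum. Our comparison uses a coupling and Cameron--Martin shifts in place of Slepian's lemma. Finally, the fact that every level has exactly one leader supplies the normalisation, so that no persistence constant has to be computed.

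\paragraph*{\textit{Outline of this article.}} Section~\ref{sec_related} discusses earlier work and some open problems. In Section~\ref{sec_gauss} we apply the argmax argument to a Gaussian profile with stationary increments. In Section~\ref{sec_profile} we transfer the resulting estimates to the local times and show that, on almost all distance scales, the profile seen from the leader is a Bessel process. Theorem~\ref{thm_limit} and Corollary~\ref{cor_return} are proved in Section~\ref{sec_limit}, and Theorem~\ref{thm_strongLaw} in Section~\ref{sec_count}. Three estimates for branching processes are proved in the appendix.

\subsection{Related work and open problems}\label{sec_related}

\paragraph*{\textit{Favourite sites.}} Almost surely, there are eventually at most three simultaneous favourite sites \cite{Tot01}, and three occur infinitely often \cite{DS18}; see \cite{HLOZ24} for higher dimensions. The largest jumps of the favourite site are determined in \cite{CRS00}. Its rate of escape is $\sqrt n/(\log n)^{1+o(1)}$ by \cite{LS04,Bas23}. We know of no polylogarithmic upper bound for $\alpha(n)$ in the literature. The closest earlier argument is that of Bass \cite{Bas23}, who bounds the probability that a fixed site is nearly a favourite during a range of levels. He combines a Ray--Knight theorem, a grid of levels and a moving boundary estimate, and we use the same three ingredients. His estimate loses a small power, whereas we need the leading constant.

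\paragraph*{\textit{Persistence and the shape at the maximum.}} Persistence of Gaussian processes was applied to favourite sites in \cite{BES00}. That Brownian motion seen from its maximum is a two-sided Bessel process goes back to Williams \cite{Wil74}. The local structure at the maximum of fractional Brownian motion is studied in \cite{Mon26}.

\paragraph*{\textit{Constants of Pickands type.}} The passage from a grid to all levels in Section~\ref{sec_count} is modelled on Pickands' method \cite{Pic69}, and \eqref{eq_kappa} is analogous to the formula for Pickands' constant in \cite{AC10}. Poisson systems of Brownian particles entered extreme value theory in \cite{BR77}.

\paragraph*{\textit{Open problems.}} We have no closed form for $\kappa$, and we do not treat the fluctuations of $\alpha(n)$. It is natural to expect Theorem~\ref{thm_strongLaw} for other centred walks with light tails, but our proof uses the branching structure of nearest neighbour paths.

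\section{The argmin of a Gaussian profile with stationary increments}\label{sec_gauss}

Throughout, $c$ and $C$ are positive absolute constants that may change from line to line. The aim of this section is Proposition~\ref{prop_shift}. It says that a small shift of the profile changes the probability of a persistence event only by a small fraction of the persistence probability.

Let $B^+,B^-$ be standard Brownian motions and $\zeta$ a standard normal variable, all independent. Put $g^\pm:=B^\pm\pm\zeta/2$ and $g:=(g^+,g^-)$, and define the profile
\[
G(0):=0,\qquad G(\pm k):=g^\pm(k-1)+g^\pm(k),\quad k=1,2,\ldots
\]
The variables $\gamma_0:=\zeta$ and $\gamma_{\pm k}:=\pm(B^\pm(k)-B^\pm(k-1))$ are i.i.d., and $G(y)-G(y-1)=\gamma_{y-1}+\gamma_y$ for all $y\in\Z$. Hence $G$ has stationary increments. Set
\[
\pcl_n:=\{G(y)\geq0\text{ for all }|y|\leq n\},\qquad Y_n:=\frac{|\zeta|+|B^+(n)|+|B^-(n)|}{\sqrt n}.
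\]
The next lemma is the packing argument of \cite[Sec.\ 2]{AH26} with an additional event.

\begin{lem}\label{lem_packing}
For $n\geq1$ and $t\geq0$ we have $\PP(\pcl_n,\,Y_n\geq t)\leq Cn^{-1}e^{-ct^2}$.
\end{lem}
\begin{proof}
For $x=1,\ldots,n$ let $E_x$ be the event obtained from $\pcl_n\cap\{Y_n\geq t\}$ by replacing $(\gamma_k)_k$ with $(\gamma_{x+k})_k$. All $E_x$ have the probability that we want to bound. On $E_x$, the point $x$ minimises $G$ over $[x-n,x+n]$. Thus $E_x\cap E_{x'}\subseteq\{G(x)=G(x')\}$, which is a null set for $x\neq x'$. Moreover, on each $E_x$ some sum of consecutive $\gamma_k$ with $-n\leq k\leq2n$ has modulus at least $t\sqrt n/3$. By L\'evy's maximal inequality, $\sum_x\PP(E_x)\leq Ce^{-ct^2}$.
\end{proof}

For the rest of the section let $M=2^I$. We show that, given $\pcl_M$, the profile has its usual size on every scale.

\begin{lem}\label{lem_moments}
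For $0\leq i\leq I$ and $\theta\geq0$ we have $\EE[\exp(\theta Y_{2^i});\pcl_M]\leq CM^{-1}e^{C\theta^2}$.
\end{lem}
\begin{proof}
Let $q_n(z):=\PP(2z+B^+(k-1)+B^+(k)\geq0,\ 1\leq k\leq n)$, which increases in $z$ and decreases in $n$. Lemma~\ref{lem_packing} gives
\[
\PP(|\zeta|\leq1)\,q_n(-\tfrac12)^2\leq\PP(\pcl_n)\leq C/n.
\]
Let $z\geq1$. With probability at least $c/z$, a Brownian motion started at $-\frac12$ is above $1$ at time $1$, then reaches $[z,\infty)$ before $0$, and is at least $z$ at the next integer time. The constraint holds up to that time, so $q_n(-\frac12)\geq c\,q_n(z)/z$. Therefore $q_n(z)\leq C(1+|z|)/\sqrt n$ for all real $z$.

If $n=2^i\leq M/2$, the Markov property at time $n$ now yields
\[
\EE[e^{\theta Y_n};\pcl_M]\leq \frac{Cn}{M}\,\EE[e^{\theta Y_n}(1+Y_n)^2;\pcl_n].
\]
This is trivially true for $n=M$ as well. Integrating the tail bound of Lemma~\ref{lem_packing} finishes the proof.
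\end{proof}

For $a=(a_0,\ldots,a_I)\in[0,\infty)^{I+1}$ put $|a|:=\sum_ia_i$ and
\[
f_a(t):=2\sum_{i=0}^Ia_i2^{-i/2}\min(t,2^i)\leq2|a|\sqrt t .
\]
We write $g+f_a$ for $(g^++f_a,g^-+f_a)$. This shift leaves $\zeta$ unchanged. It raises $G(y)$ by at least $a_i\sqrt{|y|}$ when $2^{i-1}<|y|\leq2^i$, and it raises $g^\pm(M)$ by at least $a_I\sqrt M$.

\begin{prop}\label{prop_shift}
Let $a,b\in[0,\infty)^{I+1}$ and let $F$ be a measurable functional with
$0\leq F(g)\leq(1+Y_M)^2\,\one\{g+f_b\in\pcl_M\}$. Then
\[
\EE F(g)\leq \frac CM e^{C|b|^2},\qquad |\EE F(g\pm f_a)-\EE F(g)|\leq\frac{C|a|}{M}\,e^{C(|a|+|b|)^2}.
\]
\end{prop}
\begin{proof}
Let $\Xi_a:=\sum_ia_iY_{2^i}$. By the Cameron--Martin formula, the law of $g\pm f_a$ has density $\exp(\pm\chi_a-\sigma_a^2/2)$ with respect to the law of $g$, where
\[
\chi_a:=2\sum_ia_i2^{-i/2}\big(B^+(2^i)+B^-(2^i)\big),\qquad|\chi_a|\leq2\Xi_a,\qquad\sigma_a^2:=\EE\chi_a^2\leq8|a|^2.
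\]
Convexity gives $e^{\Xi_a}\leq\sum_i(a_i/|a|)\exp(|a|Y_{2^i})$, so $\EE[e^{\Xi_a};\pcl_M]\leq CM^{-1}e^{C|a|^2}$ by Lemma~\ref{lem_moments}. The shift by $f_b$ changes each $Y_{2^i}$ by at most $4|b|$. Hence, for every $a$,
\begin{equation}\label{eq_xi}
\EE[e^{\Xi_a};\,g+f_b\in\pcl_M]\leq e^{4|a||b|}\,\EE[e^{\Xi_a+2\Xi_b};\pcl_M]\leq CM^{-1}e^{C(|a|+|b|)^2}.
\end{equation}
Both claims follow from \eqref{eq_xi} and the bounds $(1+Y_M)^2\leq e^{2Y_M}$ and, for $a\neq0$,
\[
\big|e^{\pm\chi_a-\sigma_a^2/2}-1\big|\leq(2\Xi_a+4|a|^2)\,e^{2\Xi_a+4|a|^2},\qquad\Xi_a\leq|a|\exp(\Xi_{a/|a|}).\qedhere
\]
\end{proof}

\section{The local time profile seen from a favourite site}\label{sec_profile}

From now on $r$ is a sufficiently large integer. We put $L:=\log r$ and fix
\[
M=2^I\in[rL^{-7/2},2rL^{-7/2}),\qquad\Delta:=rL^{-15/8},\qquad n_1:=\lceil L^{20}\rceil,\qquad n_2:=\lfloor rL^{-20}\rfloor .
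\]
Let $\jcl:=\{y\in\R:n_1\leq|y|\leq n_2\}$. We shall use repeatedly that, outside an event of probability at most $e^{-cL^2}$, a Brownian motion or Bessel process oscillates by at most $L$ on every unit interval of $[0,r]$.

\subsection{Brief background on local times and branching processes}

Let $T^x_r$ be the time of the $r$-th visit to $x$. The \emph{profile} of $x$ at level $r$ is
\[
w_r^x(y):=r-\xi(x+y,T_r^x),\qquad y\in\Z\setminus\{0\}.
\]
Inequalities between such functions are meant pointwise. We say that $x$ is a \emph{favourite at level $r$} if $w_r^x\geq0$. It is the leader if and only if $w_r^x\geq1$.

Let $\ell_i(y)$ be the number of visits to $x+y$ during the $i$-th excursion from $x$ after $T^x_r$. Then
\begin{equation}\label{eq_increment}
w^x_{r+s}=w^x_r-e_s,\qquad e_s(y):=\sum_{i=1}^s(\ell_i(y)-1).
\end{equation}
The process $(e_s)_{s\geq0}$ has i.i.d.\ increments, is independent of $w_r^x$, and its law depends neither on $x$ nor on $r$. We set $e_s(0):=0$. By the strong Markov property, the same holds for the random site $x_r$. We abbreviate $w_r:=w_r^{x_r}$, so that
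\begin{equation}\label{eq_same}
x_{r+s}=x_r\quad\Longleftrightarrow\quad w_r\geq e_s+1 .
\end{equation}

We recall Knight's description of the profile \cite{Kni63}, which is also the basis of \cite{Tot01,DS18}. For $k\geq0$ let $Z_k^\pm$ be the number of steps from $x\pm k$ to $x\pm(k+1)$ before $T_r^x$. For $k\geq1$ let $\iota_k^\pm:=\one\{k\leq\mp x\}$. Then $Z_0^+$ is binomial with parameters $r-1$ and $\frac12$, and $Z_0^-=r-1-Z_0^+$. Given these values, $Z^+$ and $Z^-$ are independent branching processes with immigration: $Z_k^\pm$ is a sum of $Z_{k-1}^\pm+\iota^\pm_k$ independent variables with law $(2^{-j-1})_{j\geq0}$. This law has mean $1$ and variance $2$. Finally,
\[
w_r^x(\pm k)=r-Z^\pm_{k-1}-Z^\pm_k-\iota_k^\pm .
\]
Put $\widehat g^\pm(k):=(r/2-Z_k^\pm)/\sqrt r$. The following three lemmas are proved in the appendix.

\begin{lem}\label{lem_coupling}
\begin{enumerate}
\item For every $x$ one can couple $(Z^+,Z^-)$ with $g$ so that, with probability at least $1-r^{-10}$,
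\[
|\widehat g^\pm(k)-g^\pm(k)|\leq CL^{3/4}(k+1)^{3/4}r^{-1/4},\qquad k=0,\ldots,M.
\]
\item For $rL^{-3}\leq s\leq r^2$ one can couple $e_s$ with a two-sided Brownian motion $B$ so that, with probability at least $1-r^{-9}$,
\[
|e_s(y)-2\sqrt sB(y)|\leq L^{-3}\sqrt{s|y|},\qquad y\in\jcl\cap\Z.
\]
\end{enumerate}
\end{lem}

\begin{lem}\label{lem_outer}
Let $Z$ be a branching process as above, with $Z_0=z$ and any deterministic immigration $\iota_k\in\{0,1\}$ with $\sum_k\iota_k=n<\infty$. For large $m$,
\[
\PP(Z_k\leq m\ \forall k\geq0)\leq C\,\frac{(m-z)^++\sqrt m\log m}{m}\,e^{-cn/m}.
\]
\end{lem}

\begin{lem}\label{lem_increments}
Let $\overline e_s:=\max_{0\leq t\leq s}|e_t|$ and $\underline e_s:=\max_{0\leq t\leq s}(-e_t)\in[0,s]$. For $s,n\geq1$, $v>0$ and $z\in\Z$:
\begin{enumerate}
\item $\PP(\max_{|y|\leq n}\underline e_s(y)>v\sqrt{sn})\leq Ce^{-cv^2}$;
\item $\EE\max_{|y|\leq n}\overline e_s(y)^2\leq Csn$;
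\item $\PP(\max_y\overline e_s(y)>v)\leq Cs/v$;
\item $\EE\max_{|y|\leq n}|e_s(z+y)-e_s(z)|^2\leq Csn$.
\end{enumerate}
\end{lem}

\subsection{Comparison with the Gaussian profile}

A \emph{barrier} is a function $\beta:\Z\setminus\{0\}\to\R$. We measure it by the seminorm
\[
\|\beta\|:=\sum_{i=0}^I\ \max_{2^{i-1}<|y|\leq2^i}\frac{|\beta(y)|}{\sqrt{r|y|}},
\]
and call the summands the contributions of the \emph{scales}. There are at most $2L$ scales. By Lemma~\ref{lem_increments} (b),
\begin{equation}\label{eq_scale}
\text{each scale contributes at most }C\sqrt{s/r}\text{ to }\EE\|\overline e_s\|.
\end{equation}
For a finite family $\bcl$ of barriers let
\[
N(\bcl):=\sum_{x\in\Z}\PP(w_r^x\geq\beta\text{ for some }\beta\in\bcl),\qquad b(\bcl):=\Big\|\max_{\beta\in\bcl}\beta^-\Big\|,
\]
where $\beta^-$ is the negative part. Since there is exactly one leader,
\begin{equation}\label{eq_sumRule}
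N(\{1\})=1,\qquad N(\{\beta\vee1:\beta\in\bcl\})=\PP(w_r\geq\beta\text{ for some }\beta\in\bcl).
\end{equation}

The Gaussian approximation is only valid for $|y|\leq M$. The remaining sites enter through a weight. Let $\mathcal O:=\{Z^\pm_k\leq r/2\text{ for both signs and all }k\geq M\}$ and
\[
\Phi_x(v^+,v^-):=\PP\big(\mathcal O\ \big|\ Z^\pm_M=\lceil(r/2-\sqrt r\,v^\pm)^+\rceil\big),\qquad\Psi(g):=\sum_{|x|\leq r^2}\Phi_x(g^+(M),g^-(M)).
\]
The function $\Phi_x$ is increasing in both arguments. After generation $M$ there are at least $|x|-r$ immigrants, so Lemma~\ref{lem_outer} gives
\begin{equation}\label{eq_Psi}
\Phi_x(v^+,v^-)\leq\frac{CM}{r}\Big(1+\frac{|v^+|+|v^-|}{\sqrt M}\Big)^2e^{-c|x|/r},\qquad\Psi(g)\leq CM(1+Y_M)^2 .
\end{equation}

\begin{prop}\label{prop_transfer}
Suppose that $|\beta(y)|\leq\Delta$ for all $\beta\in\bcl$ and $|y|>M$. Put
\[
H_\bcl(g):=\Psi(g)\,\one\{\sqrt r\,G\geq\beta\text{ on }0<|y|\leq M\text{ for some }\beta\in\bcl\}.
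\]
Then $|N(\bcl)-\EE H_\bcl(g)|\leq CL^{-1/16}e^{Cb(\bcl)^2}$.
\end{prop}
\begin{proof}
Let $b\in[0,\infty)^{I+1}$ list the contributions of the scales to $b(\bcl)$. By \eqref{eq_Psi}, Proposition~\ref{prop_shift} applies to $H_\bcl/(CM)$ with this $b$.

If $w_r^x\geq\beta$ for some $\beta\in\bcl$, then $Z_k^\pm\leq2r$ for all $k\geq M$. By Lemma~\ref{lem_outer}, the sites with $|x|>r^2$ contribute at most $Cre^{-cr}$ to $N(\bcl)$. From now on let $|x|\leq r^2$.

\textit{Step 1: the sites beyond $M$.} Let $Z^*:=\max_{k\geq M}(Z_k^+\vee Z_k^-)$ and $\mathcal T:=\{|Z^*-r/2|\leq2\Delta\}$. If $Z^*<r/2-2\Delta$, then $\mathcal O$ holds and $w_r^x\geq\Delta$ on $|y|>M$. If $Z^*>r/2+2\Delta$, then $\mathcal O$ fails. In that case consider the first $k\geq M$ with $Z_k^\pm>r/2+2\Delta$. By Chernoff's bound, $Z^\pm_{k+1}\geq r/2$ except with probability $r^{-11}$, and then $w_r^x(\pm(k+1))<-\Delta$. Hence, outside $\mathcal T$ and an event of probability $r^{-10}$, each of the conditions ``$w_r^x\geq\beta$ on $|y|>M$'' is equivalent to $\mathcal O$.

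On $\mathcal T$, one of the two processes enters $[r/2-2\Delta,\infty)$, and neither exceeds $r/2+2\Delta$. Let $\widehat Y:=(|\widehat g^+(M)|+|\widehat g^-(M)|)/\sqrt M$. The strong Markov property, Lemma~\ref{lem_outer} and $\Delta\leq L^{-1/8}\sqrt{rM}$ give the two bounds
\[
\PP(\mathcal T\mid Z_M^\pm)\leq C\,\frac\Delta r\sqrt{\frac Mr}\,(1+\widehat Y),\qquad\PP(\mathcal T\mid Z_M^\pm)\leq\frac{CM}r(1+\widehat Y)^2e^{-c|x|/r}.
\]
Their geometric mean is at most
\begin{equation}\label{eq_tie}
CL^{-1/16}\,\frac Mr\,(1+\widehat Y)^2e^{-c|x|/r}.
\end{equation}

\textit{Step 2: the sites up to $M$.} Let $\mathcal I_x$ be the event that $w_r^x\geq\beta$ on $0<|y|\leq M$ for some $\beta\in\bcl$. By Step 1 and the Markov property, the term of $x$ in $N(\bcl)$ differs from $\EE[\Phi_x(\widehat g^+(M),\widehat g^-(M));\mathcal I_x]$ by at most $\PP(\mathcal I_x\cap\mathcal T)+r^{-10}$.

Put $\rho_i:=CL^{3/4}(2^i/r)^{1/4}$ with $C$ large, so that $|\rho|\leq CL^{-1/8}$. On the event of Lemma~\ref{lem_coupling} (a), the values $w_r^x(y)/\sqrt r$ for $0<|y|\leq M$ and $\widehat g^\pm(M)$ lie between the values of $G(y)$ and $g^\pm(M)$ computed from $g-f_\rho$ and from $g+f_\rho$. By monotonicity,
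\[
\EE H_\bcl(g-f_\rho)-Cr^{-8}\leq\sum_{|x|\leq r^2}\EE[\Phi_x(\widehat g^+(M),\widehat g^-(M));\mathcal I_x]\leq\EE H_\bcl(g+f_\rho)+Cr^{-8}.
\]
In the same way, \eqref{eq_tie} gives
\[
\sum_{|x|\leq r^2}\PP(\mathcal I_x\cap\mathcal T)\leq CL^{-1/16}M\,\EE[(1+Y_M)^2;\,g+f_{b+\rho}\in\pcl_M]+Cr^{-8}.
\]
An application of Proposition~\ref{prop_shift} to the last two displays completes the proof.
\end{proof}

\begin{cor}\label{cor_stability}
\begin{enumerate}
\item Let $\omega\geq0$ be a barrier with $|\beta|+\omega\leq\Delta$ on $|y|>M$ for all $\beta\in\bcl$. Then
\[
N(\bcl)\leq Ce^{Cb(\bcl)^2},\qquad N(\bcl)-N(\bcl+\omega)\leq C(\|\omega\|+L^{-1/16})\,e^{Cb(\bcl)^2}.
\]
\item If $|\beta|,|\beta'|\leq\Delta/4$ on $|y|>M$, then
\[
|\PP(w_r\geq\beta)-\PP(w_r\geq\beta')|\leq C(\|\beta-\beta'\|+L^{-1/16}).
\]
\end{enumerate}
\end{cor}
\begin{proof}
The first bound in (a) follows from Propositions~\ref{prop_shift} and~\ref{prop_transfer}. It implies the second one if $\|\omega\|>1$. Otherwise let $a$ list the contributions of the scales to $\|\omega\|$. Then $H_{\bcl+\omega}(g)\geq H_\bcl(g-f_a)$, and the same two propositions apply. For (b), use \eqref{eq_sumRule} and (a) with $\bcl=\{(\beta\wedge\beta')\vee1\}$ and $\omega=|\beta-\beta'|$.
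\end{proof}

We can now identify the profile of the leader. Let $(R(y))_{y\geq0}$ and $(R(-y))_{y\geq0}$ be independent three-dimensional Bessel processes started at $0$.

\begin{prop}\label{prop_bessel}
Uniformly over all finite families $\bcl$ of barriers,
\[
\PP(\exists\beta\in\bcl:w_r\geq\beta\text{ on }\jcl\cap\Z)=\PP(\exists\beta\in\bcl:2\sqrt rR\geq\beta\text{ on }\jcl\cap\Z)+O(L^{-1/16}).
\]
\end{prop}
\begin{proof}
Let $F(\varphi):=\one\{\exists\beta\in\bcl:\sqrt r\varphi\geq\beta\text{ on }\jcl\cap\Z\}$. By \eqref{eq_sumRule} and Proposition~\ref{prop_transfer}, the left-hand side equals $\EE H_1(g)+O(L^{-1/16})$, where
\[
H_1(g):=\Psi(g)F(G)\,\one\{G\geq r^{-1/2}\text{ on }0<|y|\leq M\}.
\]

\textit{Step 1: a continuous constraint.} Choose $n_0=2^{i_0}\in[L^{10},2L^{10})$. Let $\mathcal Q\subseteq\pcl_M$ be the event that $\pcl_{n_0}$ holds and $g^\pm>0$ on the real interval $[n_0,M]$. Regard $g$ as the function $\pm y\mapsto g^\pm(y)$, $y>0$, and put $H_2(g):=\Psi(g)F(2g)\one_{\mathcal Q}$. Let $a$ have the single non-zero entry $a_{i_0}=L^{-4}$. Then $f_a(1)\geq r^{-1/2}$ and $f_a\geq2L$ on $[n_0,\infty)$. If $g^\pm$ oscillate by at most $L$ on unit intervals, it follows that
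\[
H_2(g-f_a)\leq H_1(g)\leq H_2(g+f_a).
\]
By \eqref{eq_Psi} and the Cauchy--Schwarz inequality, the exceptional event contributes $O(1/r)$ to the expectations. Proposition~\ref{prop_shift} shows that the left-hand side of the claim is $\EE H_2(g)+O(L^{-1/16})$. For $\bcl=\{0\}$ this says that the measure $\nu:=\Psi(g)\one_{\mathcal Q}\,\PP$ has mass $1+O(L^{-1/16})$.

\textit{Step 2: Bessel bridges.} Under $\nu$, and given $g^\pm(n_0)$ and $g^\pm(M)$, the two paths on $[n_0,M]$ are independent Brownian bridges conditioned to be positive. These are Bessel bridges. Consider one of them, with end points $z$ and $z'$. Up to a set of $\nu$-measure $O(1/r)$ we have $z\leq L\sqrt{n_0}$ and $z'\leq L\sqrt M$. On $[n_1,n_2]$, the law of the bridge has density
\[
\frac{p_{n_1-n_0}(z,R(n_1))}{p_{n_1}(0,R(n_1))}\cdot\frac{p_{M-n_2}(R(n_2),z')}{p_{M-n_0}(z,z')},\qquad p_t(v,v')=\sqrt{\frac2\pi}\,\frac{v'^2}{t^{3/2}}\,e^{-\frac{v^2+v'^2}{2t}}\,\frac{\sinh(vv'/t)}{vv'/t},
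\]
with respect to the law of $R$. Since $n_0/n_1$ and $n_2/M$ are $O(L^{-10})$, this density is $1+O(1/L)$ on the event $\{R(n_1)\leq L\sqrt{n_1},\,R(n_2)\leq L\sqrt{n_2}\}$. That event has probability $1-O(1/L)$. The two laws are therefore at total variation distance $O(1/L)$, and $\EE H_2(g)=\EE F(2R)+O(L^{-1/16})$.
\end{proof}

\section{Scaling limit of the leader}\label{sec_limit}

By \eqref{eq_same} and Proposition~\ref{prop_bessel}, it remains to study a Bessel process above a small independent barrier. We first do this and then return to the walk.

\subsection{A Bessel process above a random barrier}

Fix $t_i$ and $u_i$ as in Theorem~\ref{thm_limit}, and put $t_0:=0$. Let $B_1,\ldots,B_K$ be two-sided Brownian motions, independent of each other and of $R$. Define
\begin{equation}\label{eq_phi}
\Gamma_i:=\sum_{l\leq i}\sqrt{t_l-t_{l-1}}\,B_l,\qquad\phi(y):=0\vee\max_{i:\,r^{u_i}\leq|y|}\Gamma_i(y).
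\end{equation}
For fixed $y$, the vector $(\Gamma_i(y))_i$ has the law of $\sqrt{|y|}\,(W(t_i))_i$.

\begin{lem}\label{lem_poisson}
With $\mu$ as in \eqref{eq_U},
\[
\lim_{r\to\infty}\PP(R>\phi/L\text{ on }[n_1,n_2])=\exp\Big(-\frac1{\sqrt{2\pi}}\int_0^1\mu(v)\dd v\Big).
\]
\end{lem}
\begin{proof}
Let $\Theta:=\phi/(LR)$ and $\tau:=\inf\{y\geq n_1:\Theta(y)\geq1\}$. Since $\EE[1/R(y)]=\sqrt{2/(\pi y)}$, we have $\EE\Theta(y)=O(1/L)$ uniformly in $y$.

The points $r^{u_i}$ cut $[n_1,n_2]$ into at most $K+1$ pieces. On each piece, $\phi$ is the maximum of $0$ and a fixed set of the $\Gamma_i$. This maximum is a continuous submartingale on $[0,\infty)$. Its increasing part $A$ satisfies $\EE A(y)=\mu\sqrt y$, where $\mu$ is the corresponding constant value of $\mu(\cdot)$. Define
\[
\Lambda(y):=\frac1L\int_{n_1}^y\frac{\mathrm{d}A}{R},
\]
using on each piece its own $A$. The process $1/R$ is a local martingale independent of $\phi$, so $\Theta-\Lambda$ is a local martingale on each piece. Before $\tau$ we have $0\leq\Theta<1$, and $\Theta(\tau)=1$ unless $\tau$ is the left end point of a piece, which has probability $O(1/L)$. We apply optional stopping on each piece, and remove the localisation by bounded convergence for $\Theta$ and monotone convergence for $\Lambda$. The boundary terms are $O(1/L)$, so
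\begin{equation}\label{eq_compensator}
\PP(\tau\leq y)=\EE\Lambda(\tau\wedge y)+O(1/L),\qquad n_1\leq y\leq n_2.
\end{equation}

Realise $R$ as the norm of a three-dimensional Brownian motion. Brownian scaling is a mixing transformation, and $A$ commutes with it by uniqueness of the Doob--Meyer decomposition. For each of the finitely many processes $A$, the sequence $(\int_{e^n}^{e^{n+1}}\mathrm{d}A/R)_n$ is therefore stationary and ergodic. Its mean is
\[
\int_1^e\frac{\mu}{2\sqrt y}\sqrt{\frac2{\pi y}}\dd y=\frac\mu{\sqrt{2\pi}}.
\]
Put $\lambda(v):=(2\pi)^{-1/2}\int_0^v\mu$. The $L^1$ ergodic theorem and monotonicity give
\[
\EE\sup_{n_1\leq y\leq n_2}\Big|\Lambda(y)-\lambda\Big(\frac{\log y}L\Big)\Big|\to0 .
\]
Recall that $\log n_1=o(L)$ and $\log n_2\sim L$. By \eqref{eq_compensator}, the function $q(v):=\PP(\tau>r^v\wedge n_2)$ satisfies $q(v)=1-\int_0^vq\dd\lambda+o(1)$, uniformly in $v\in[0,1]$. Gronwall's lemma yields $q(1)\to e^{-\lambda(1)}$.
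\end{proof}

To exclude late returns we need a cruder bound that is uniform in the height of the barrier.

\begin{lem}\label{lem_decay}
Let $B$ be a Brownian motion independent of $R$. For $0<\delta\leq1$,
\[
\PP\big(R(y)\geq\delta(B(y)-\sqrt y)\text{ for all }y\in[n_1,n_2]\big)\leq Ce^{-c\delta L}.
\]
\end{lem}
\begin{proof}
Write $R=|\mathbf B|$ with a three-dimensional Brownian motion $\mathbf B$. Consider the indices $n$ with $[4^n,4^{n+1}]\subseteq[n_1,n_2]$; their number lies between $L/2$ and $L$. The vectors $Q_n:=2^{-n}(\mathbf B(4^n),B(4^n))$ are jointly Gaussian, with a covariance matrix of operator norm at most $3$. Thus $\EE\exp(\sum_n|Q_n|^2/12)\leq e^{CL}$. For a suitable absolute constant $C_0$, at least $L/4$ indices satisfy $|Q_n|\leq C_0$, except with probability $e^{-L}$. Call these indices good.

Condition on the past at a time $y=4^n$ with $n$ good. With probability at least $c$, we have $B(y')-\sqrt{y'}>\sqrt y$ for all $y'\in[2y,4y]$. Independently, with probability at least $c\delta$, the motion $\mathbf B$ hits the centred ball of radius $\delta\sqrt y$ during $[2y,4y]$. So the inequality is violated in $[y,4y]$ with conditional probability at least $c\delta$. Hence the indicator of no violation up to $4^n$, divided by $(1-c\delta)$ to the power of the number of good indices below $n$, is a supermartingale. The probability in question is at most $(1-c\delta)^{L/4}+e^{-L}$.
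\end{proof}

\subsection{Displacement and returns}

\begin{proof}[Proof of Theorem~\ref{thm_limit}]
Let $\mathcal D$ be the event that $|x_{r+s_i}-x_r|<r^{u_i}$ for all $i$. All random barriers below are jointly independent of $w_r$. Call two of them \emph{equivalent} if the seminorm of their difference tends to $0$ in probability and if, with probability tending to $1$, both are bounded by $\Delta/4$ on $|y|>M$. By Corollary~\ref{cor_stability} (b), applied conditionally, passing to an equivalent barrier changes $\PP(w_r\geq\beta)$ by $o(1)$.

\textit{Step 1:} We show that $\PP(\mathcal D)=\PP(w_r\geq\beta)+o(1)$, where
\[
\beta(y):=1+\Big(0\vee\max_{i:\,r^{u_i}\leq|y|}e_{s_i}(y)\Big).
\]
If $w_r\geq\beta$, then no site at distance at least $r^{u_i}$ from $x_r$ collects $r+s_i$ visits before $x_r$ does. So $\mathcal D$ holds.

Conversely, assume $\mathcal D$ and fix $i$. Put $y':=x_{r+s_i}-x_r$ and $d_i:=r^{(1+u_i)/2}$. Let $r+\sigma$ be the local time of $x_r$ at the moment when $\xi^*$ reaches $r+s_i$. If $y'=0$, then $\sigma=s_i$. Otherwise $\sigma<s_i$, and at the next visit to $x_r$ the site $x_r+y'$ has at least $r+s_i$ visits. By \eqref{eq_increment} and $w_r\geq1$, this gives $s_i-\sigma\leq e_{\sigma+1}(y')$. Since $|y'|<r^{u_i}$, Lemma~\ref{lem_increments} (b) shows that $s_i-\sigma\leq d_i$ outside an event of probability $O(L^{-2})$. At the $(r+\sigma)$-th visit to $x_r$ all local times are at most $r+s_i$. Hence
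\[
w_r\geq e_\sigma-d_i\geq e_{s_i}-d_i-\eta_i,\qquad\eta_i:=\max_{s_i-d_i\leq t\leq s_i}|e_{s_i}-e_t|.
\]
Thus, up to an event of probability $o(1)$, $\mathcal D$ implies $w_r\geq\beta'$, where
\[
\beta'(y):=0\vee\max_{i:\,L^4r^{u_i}\leq|y|}\big(e_{s_i}(y)-d_i-\eta_i(y)\big).
\]
Each range $r^{u_i}\leq|y|<L^4r^{u_i}$ meets $O(\log L)$ scales, and $\eta_i$ has the law of $\overline e_{\lfloor d_i\rfloor}$. By \eqref{eq_scale},
\[
\EE\|\beta-\beta'\|=O\Big(r^{-1/2}+\frac{\log L}L+L^{-2}+\sum_iL\sqrt{d_i/r}\Big)=o(1).
\]
Together with $0\leq\beta'\leq\beta$ and Lemma~\ref{lem_increments} (c), this shows that $\beta$ and $\beta'$ are equivalent.

\textit{Step 2:} We apply Lemma~\ref{lem_coupling} (b) to the independent increments $e_{s_l}-e_{s_{l-1}}$, where $s_0:=0$, and define $\phi$ by \eqref{eq_phi} from the resulting Brownian motions. For $\theta\in\{0,1\}$ put
\[
\beta_\theta(y):=2\sqrt r\,\big(\phi(y)/L+\theta L^{-2}\sqrt{|y|}\big)\one_\jcl(y).
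\]
Both barriers are equivalent to $\beta$. Indeed, only $O(\log L)$ scales meet the complement of $\jcl$, and there we use \eqref{eq_scale}. On $\jcl$, the coupling error and the term with $\theta$ have seminorm $O(1/L)$. Replacing $\sqrt{s_l-s_{l-1}}$ by $\sqrt{(t_l-t_{l-1})r}/L$ costs $o(1/L)$ per scale in expectation. Proposition~\ref{prop_bessel} now gives, for both values of $\theta$,
\[
\PP(\mathcal D)=\PP\big(R(y)\geq\phi(y)/L+\theta L^{-2}\sqrt{|y|}\text{ for all }y\in\jcl\cap\Z\big)+o(1).
\]
For $\theta=0$ the last probability is at least $\PP(R>\phi/L\text{ on }\jcl)$. For $\theta=1$ it is at most $\PP(R>\phi/L\text{ on }\jcl)+o(1)$. To see this, compare a real $y$ with the next integer away from $0$; the margin is at least $L^8$ and the oscillations are $O(L)$. The two halves of $\jcl$ are independent, so Lemma~\ref{lem_poisson} and \eqref{eq_U} give the theorem.
\end{proof}

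\begin{proof}[Proof of Corollary~\ref{cor_return}]
We may assume $u>0$. By \eqref{eq_U} we have $\PP(U(1)>u,\,U(2)=0)>0$, because $\EE[0\vee W(1)\vee W(2)]>\EE[0\vee W(2)]$. By Theorem~\ref{thm_limit} and Fatou's lemma, the event in the corollary has positive probability. A permutation of the first $n$ steps changes local times only in $[-n,n]$. By \cite{BG85}, the leaders of the original and of the permuted walk eventually lie outside this interval, and then they coincide. The Hewitt--Savage law finishes the proof.
\end{proof}

\begin{lem}\label{lem_returns}
Let $\scl\subseteq[rL^{-3},\infty)$ be a set of integers that has at most $(\log s)^4$ elements in $[s,2s]$ for every $s\geq rL^{-3}$. Then
\[
\PP(x_{r+s}=x_r\text{ for some }s\in\scl)\leq C\sum_{s\in\scl,\ s\leq r}\exp\big(-cL\sqrt{s/r}\big)+CL^{-1/16}.
\]
\end{lem}
\begin{proof}
First let $s>r^2$. By \eqref{eq_same}, $x_{r+s}=x_r$ implies $e_s\leq r$. The branching process $Z$ generated by the $s$ excursions on the positive side then satisfies $Z_k+Z_{k+1}\leq s+r$ for all $k$. Put $m:=\lceil s/2+s^{3/5}\rceil$. If $Z$ exceeds $m$, then its next value is at least $s/2$ except with probability $1/s$, and the constraint fails. By Lemma~\ref{lem_outer}, $Z$ stays below $m$ with probability at most $Cs^{-2/5}$. These $s$ therefore contribute at most $r^{-1/2}$ in total.

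There are $O(L^5)$ remaining values of $s$. We condition on $(e_s)_s$ and apply Proposition~\ref{prop_bessel} once, to the family of all these $e_s$. A union bound then leaves us with
\[
CL^{-1/16}+\sum_{s\in\scl,\ s\leq r^2}\PP(2\sqrt rR\geq e_s\text{ on }\jcl\cap\Z).
\]
Put $\delta:=\min(1,\sqrt{s/r})\geq L^{-3/2}$. By Lemma~\ref{lem_coupling} (b), the inequality $R\geq0$ and the oscillation bound, the event in the sum implies that of Lemma~\ref{lem_decay}, up to probability $r^{-8}$. The terms with $s>r$ add up to $O(L^5e^{-cL})$, and the claim follows.
\end{proof}

\section{The number of favourite sites}\label{sec_count}

We count the favourites in the windows of levels $\wcl_j:=[2^j,2^{j+1})$, where $j$ is large. Let $V_j$ be the number of sites that are a favourite at some level in $\wcl_j$. With $L_j:=j\log2$ and $h>0$, define the grid
\[
\wcl_j(h):=\big\{\lceil2^j\exp(kh/L_j^2)\rceil:k=0,1,\ldots\big\}\cap\wcl_j .
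\]
For fixed $h$, and uniformly for $1/j\leq h\leq1$, it has $(1+o(1))L_j^2\log2/h$ points, and its spacing near $r$ is $(1+o(1))hr/L^2$. Let $X_j(h)\leq V_j$ be the number of different values of $x_r$ for $r\in\wcl_j(h)$.

\subsection{The mean}

We first show that a fine grid misses few favourites. This includes the sites that are favourites only through ties.

\begin{lem}\label{lem_grid}
There is $h_0\in(0,1)$ such that for $1/j\leq h\leq h_0/4$,
\[
\EE[V_j-X_j(h)]\leq Cj^2(h^{1/4}+j^{-1/16}).
\]
\end{lem}
\begin{proof}
The grid divides $\wcl_j$ into cells, each starting at a grid point. Group them into $O(j^2)$ blocks of at most $h_0/(2h)$ consecutive cells. A block consists of levels $r+t$ with $0\leq t\leq s$, where $s\leq h_0r/L^2$. Let $r+t'$ be the first level of the cell containing $r+t$, and put
\[
\bcl:=\{e_t:0\leq t\leq s\},\qquad\omega:=1+\max_{0\leq t\leq s}(e_{t'}-e_t)\in[1,s+1].
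\]
By \eqref{eq_increment}, a site $x$ is a favourite at some level of the block if and only if $w_r^x\geq\beta$ for some $\beta\in\bcl$. If $w_r^x\geq e_t+\omega$, then $x$ is the leader at the grid level $r+t'$. Since $(e_t)_t$ is independent of $w_r^x$ and its law does not depend on $x$, the expected number of favourites missed in the block is at most $\EE[N(\bcl)-N(\bcl+\omega)]$.

We have $b(\bcl)=\|\underline e_s\|$. By Lemma~\ref{lem_increments} (a), this is at most $C\sqrt{h_0}$ times an average of variables with uniformly sub-Gaussian tails. By convexity we can fix $h_0$ so small that $\EE\exp(2Cb(\bcl)^2)$ is bounded, where $C$ is the constant of Corollary~\ref{cor_stability}.

There are at most $1/h$ cells in the block, each of length at most $Chr/L^2$. Bounding a maximum of fourth powers by their sum, Lemma~\ref{lem_increments} (a) shows that each scale contributes to $\|\omega-1\|$ a variable of $L^4$-norm at most $Ch^{-1/4}\sqrt h/L$. Hence $(\EE\|\omega\|^2)^{1/2}\leq Ch^{1/4}$.

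On the event $\{\max_y\overline e_s(y)\leq\Delta/2\}$ we apply the second bound in Corollary~\ref{cor_stability} (a). The complement has probability at most $CL^{-1/8}$ by Lemma~\ref{lem_increments} (c), and there we use $N(\bcl)\leq N(\{-\underline e_s\})\leq Ce^{Cb(\bcl)^2}$. The Cauchy--Schwarz inequality gives the bound $C(h^{1/4}+L^{-1/16})$ for each block.
\end{proof}

\begin{prop}\label{prop_mean}
The limit $\kappa$ in \eqref{eq_kappa} exists, $0<\kappa<\infty$, and $\EE V_j\sim\kappa L_j^2\log2$.
\end{prop}
\begin{proof}
Fix $h>0$ and let $p(h):=\PP(U(kh)>0\ \forall k\geq1)$. Counting each site at its last appearance,
\[
X_j(h)=\sum_{r\in\wcl_j(h)}\one\{x_{r'}\neq x_r\text{ for all }r'\in\wcl_j(h)\text{ with }r'>r\}.
\]
Let $r+s_1<r+s_2<\ldots$ be the grid points after $r$. Then $s_kL^2/r\to kh$ for fixed $k$, and $s_k\geq ckhr/L^2$ for all $k$. Fix $K$ and disregard the last $K$ grid points. Theorem~\ref{thm_limit} with all $u_i=0$ and inclusion--exclusion give
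\[
\PP(x_{r+s_k}\neq x_r,\ 1\leq k\leq K)\to\PP(U(kh)>0,\ 1\leq k\leq K).
\]
The convergence is uniform in $r\in\wcl_j(h)$, because the theorem holds for arbitrary sequences. By Lemma~\ref{lem_returns}, a return at some $k>K$ has probability at most $C\sum_{k>K}e^{-c\sqrt{kh}}+o(1)$. Letting $j\to\infty$ and then $K\to\infty$, we obtain
\[
\frac{\EE X_j(h)}{L_j^2\log2}\to\frac{p(h)}h .
\]
Put $v_j:=\EE V_j/(L_j^2\log2)$. For $h\leq h_0/4$, Lemma~\ref{lem_grid} yields
\[
\frac{p(h)}h\leq\liminf_jv_j\leq\limsup_jv_j\leq\frac{p(h)}h+Ch^{1/4}.
\]
So $v_j$ and $p(h)/h$ converge to the same finite limit $\kappa$. The first inequality holds for every $h>0$, and $p(h)\geq1-\sum_{k\geq1}e^{-\sqrt{kh}/\pi}>0$ for large $h$. Thus $\kappa>0$.
\end{proof}

\subsection{Almost sure convergence}

The counts in distant windows are almost independent, because the leader hardly depends on the beginning of the walk. To make this precise, put $d_j:=\lfloor2^jj^{-12}\rfloor$ and $d_j':=\lfloor2^jj^{-10}\rfloor$. Let $S'$ be the walk obtained by deleting the first $d_j$ excursions from the origin, and let $x'_r$ and $w'_r$ be its leaders and their profiles.

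\begin{lem}\label{lem_restart}
For $r\in\wcl_j$ we have $\PP(x_r\neq x'_{r-d_j'})\leq Cj^{-1/16}$.
\end{lem}
\begin{proof}
Write $r':=r-d'_j$ and $x':=x'_{r'}$. Let $D(z)$ be the number of visits to $z$ in the deleted part, so that $D(0)=d_j$. Then $D$ is independent of $S'$, and $D-d_j$ has the law of $e_{d_j}$. By Lemma~\ref{lem_increments} (c), we have $\max D\leq d_j'$ with probability $1-O(j^{-2})$. On this event put $t:=d_j'-D(x')\in[0,d'_j]$. The $r$-th visit of $S$ to $x'$ is the $(r'+t)$-th visit of $S'$, and
\[
w_r^{x'}(y)=w'_{r'}(y)-e_t(y)+D(x')-D(x'+y).
\]
Here $(e_t)_t$ is built from the excursions of $S'$ after its $r'$-th visit to $x'$.

Let $\omega(y):=\min(L^{-2}\sqrt{r|y|},\,rL^{-4})$. We apply Lemma~\ref{lem_increments} (b) and (d) for the $O(j)$ dyadic values $n\leq2r$, the latter conditionally on $x'$, and we use (c) for the bound by $rL^{-4}$. Together with Chebyshev's inequality, this shows that with probability $1-O(j^{-2})$,
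\[
1+\overline e_{d'_j}(y)+|D(x'+y)-D(x')|\leq\omega(y)\qquad\text{for all }y\neq0.
\]
Since $\|\omega\|=O(1/L)$, Corollary~\ref{cor_stability} (b) at level $r'$, with the barriers $0$ and $\omega$, gives $w'_{r'}\geq\omega$ with probability $1-O(j^{-1/16})$. On the intersection of these events we have $w_r^{x'}\geq1$, that is, $x_r=x'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_strongLaw}]
Let $\alpha^*(m)$ be the number of sites that are a favourite at some level $r\leq m$. Put $h_j:=j^{-1/32}$ and $X_j:=X_j(h_j)$. The grid $\wcl_j(h_j)$ has $O(j^{2+1/32})$ points. All sums over $j$ below start at a large fixed index.

\textit{Step 1: three error terms.} Let $X_j'$ be the number of different values of $x'_{r-d'_j}$ for $r\in\wcl_j(h_j)$. Let $O_j$ be the number of $r\in\wcl_j(h_j)$ such that $x_r$ is also the leader at a point of $\bigcup_{k>j}\wcl_k(h_k)$. Lemmas~\ref{lem_grid} and~\ref{lem_restart} give
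\[
\EE[V_j-X_j]\leq Cj^{2-1/128},\qquad\EE|X_j-X'_j|\leq Cj^{2-1/32}.
\]
Only $O(j^{1+1/32})$ grid points exceed $2^{j+1}(1-1/j)$. For any other grid point $r$, all later windows are at distance at least $r/j$, so by Lemma~\ref{lem_returns} it is counted in $O_j$ with probability $O(j^{-1/16})$. Hence $\EE O_j\leq Cj^{2-1/32}$. It follows that $\sum_jj^{-3}(V_j-X_j+|X_j-X_j'|+O_j)$ has finite mean. By Kronecker's lemma,
\[
\sum_{j\leq J}\big(V_j-X_j+|X_j-X_j'|+O_j\big)=o(J^3)\qquad\text{a.s.}
\]
Moreover, $\sum_{j\leq J}(X_j-O_j)\leq\alpha^*(2^{J+1}-1)\leq\sum_{j\leq J}V_j+O(1)$ a.s. Therefore
\begin{equation}\label{eq_reduction}
\alpha^*(2^{J+1}-1)=\sum_{j\leq J}X_j'+o(J^3)\qquad\text{a.s.}
\end{equation}

\textit{Step 2: the law of large numbers.} The leader at level $r$ is known by the time of the $r$-th visit to the origin. So $X'_j$ is a function of the excursions of $S$ from the origin with indices in $(d_j,d_j+2^{j+1}]$. In particular, $X_j'$ and $X_k'$ are independent if $k-j\geq C\log k$. Since $0\leq X'_j\leq Cj^{2+1/32}$,
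\[
\operatorname{Var}\Big(\sum_{j\leq J}X'_j\Big)\leq CJ^{5+1/16}\log J .
\]
By Proposition~\ref{prop_mean} and Step 1, the mean of this sum is $(1+o(1))\frac\kappa3(J\log2)^3$. Chebyshev's inequality and the Borel--Cantelli lemma show that the sum is a.s.\ asymptotic to its mean along the squares $J=k^2$. By \eqref{eq_reduction} and the monotonicity of $\alpha^*$,
\[
\alpha^*(m)\sim\frac\kappa3(\log m)^3\qquad\text{a.s.}
\]

\textit{Step 3: from levels to times.} A site that is a favourite at time $k$ is also one at the time of its last visit up to $k$. This gives $\alpha^*(\xi^*(n)-1)\leq\alpha(n)\leq\alpha^*(\xi^*(n))$. Kesten's law of the iterated logarithm \cite{Kes65} states that $\limsup_n\xi^*(n)/\sqrt{2n\log\log n}=1$ a.s. On the other hand, $\xi^*(n)\geq n/(2\max_{k\leq n}|S_k|+1)=n^{1/2-o(1)}$ a.s. Thus $\log\xi^*(n)\sim\frac12\log n$, and $\alpha(n)\sim\frac\kappa{24}(\log n)^3$ a.s.
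\end{proof}

\appendix
\section{Appendix}

\subsection{Gaussian coupling of the profile}

We use the theorem of Koml\'os, Major and Tusn\'ady \cite{KMT76} in the following form. A centred random walk $\Sigma$ whose steps have variance $\sigma^2$ and a finite exponential moment near $0$ can be coupled with a Brownian motion $W$ so that, for all $n\geq1$ and $v>0$,
\[
\PP\Big(\max_{k\leq n}|\Sigma(k)-\sigma W(k)|>C\log n+v\Big)\leq Ce^{-cv}.
\]
The constants depend only on the step law.

\begin{proof}[Proof of Lemma~\ref{lem_coupling}]
(a) Each of the finitely many estimates used below fails with probability at most $r^{-11}$. Couple $Z_0^+$ with $\zeta$ so that $|Z_0^\pm-r/2\pm\sqrt r\zeta/2|\leq CL$, and note that $|\zeta|\leq C\sqrt L$. We treat the two sides independently and drop the sign. Listing the offspring numbers generation by generation, we can write
\[
Z_k=Z_0+\sum_{l\leq k}\iota_l+\Sigma(m_k),\qquad m_k:=\sum_{l=1}^k(Z_{l-1}+\iota_l),
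\]
where $\Sigma$ is a centred random walk with step variance $2$, independent of $Z_0$. Couple $\Sigma$ with a Brownian motion $W$ so that $|\Sigma(n)+\sqrt2W(n)|\leq CL$ for all $n\leq r^2$. A union bound also gives
\[
|W(t)-W(t')|\leq C\sqrt{L(|t-t'|+1)},\qquad0\leq t,t'\leq r^2 .
\]
If $k\leq M$ and $Z_l\leq r-1$ for all $l<k$, then $m_k\leq kr$ and hence $|Z_k-r/2|\leq C\sqrt{rL(k+1)}=o(r)$. By induction this bound holds for all $k\leq M$. Summing it gives $|m_k-kr/2|\leq Ck^{3/2}\sqrt{rL}$, and therefore
\[
|W(m_k)-W(kr/2)|\leq CL^{3/4}k^{3/4}r^{1/4}.
\]
The claim follows with $B(t):=\sqrt{2/r}\,W(rt/2)$, since the immigration contributes at most $k/\sqrt r\leq k^{3/4}r^{-1/4}$ to $\widehat g(k)$.

(b) The function $1-e_s$ has the law of $w^0_{s+1}$. We apply (a) at level $s+1$, where its range contains $[0,n_2]$, and put $B(\pm y):=-B^\pm(y)$ for $y\geq0$. For $y\in\jcl\cap\Z$, the coupling error divided by $\sqrt{s|y|}$ is at most $CL^{3/4}(n_2/s)^{1/4}\leq CL^{-7/2}$. By the oscillation bound, $|G(y)+2B(y)|\leq2L\leq2L^{-9}\sqrt{|y|}$ outside an event of probability $e^{-cL^2}$. The additive constant $1$ and the replacement of $\sqrt{s+1}$ by $\sqrt s$ cause smaller errors.
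\end{proof}

\subsection{Maximal inequalities for the branching processes}

\begin{proof}[Proof of Lemma~\ref{lem_outer}]
We may assume $z\leq m$. Put $\overline m:=m+\sqrt m\log m$ and $u(z):=(\overline m-z)(2\overline m+z)$, so that $u\leq u(0)=2\overline m^2$ on $[0,\infty)$. Consider one step from a state $z\leq m$ with immigration $\iota$. The new state $Z'$ has mean $z':=z+\iota$ and variance $2z'$. Thus
\[
\EE u(Z')=u(z')-2z'\leq u(z)-\overline m\iota-2z' .
\]
The negative part $u^-(Z')$ vanishes unless $Z'>\overline m$. By Bernstein's inequality its mean is at most $1$, and it is zero if $z'=0$. Consequently,
\[
\EE u^+(Z')\leq u(z)-\overline m\iota\leq u(z)\Big(1-\frac\iota{2\overline m}\Big).
\]
So $u^+(Z_k)\prod_{l\leq k}(1-\iota_l/(2\overline m))^{-1}$, stopped when $Z$ exceeds $m$, is a non-negative supermartingale. The process $Z$ is critical and has finitely many immigrants, so it is eventually $0$. Fatou's lemma gives
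\[
2\overline m^2\Big(1-\frac1{2\overline m}\Big)^{-n}\,\PP(Z_k\leq m\ \forall k)\leq u(z)\leq3\overline m(\overline m-z).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem_increments}]
By symmetry it suffices to treat the positive side. Let $Z_k^{(t)}$ be the number of steps from $x+k$ to $x+k+1$ in the first $t$ excursions from $x$, and put $\widetilde Z_t(k):=Z_k^{(t)}-t/2$. Then $e_t(k)=\widetilde Z_t(k-1)+\widetilde Z_t(k)$ for $k\geq1$. The array $\widetilde Z_t(k)$ has i.i.d.\ centred increments in $t$ and is a martingale in $k$ for fixed $t$. For a non-negative convex function $\varphi$, Doob's $L^2$ inequality, applied first in $t$ and then in $k$, gives
\[
\EE\max_{t\leq s,\,k\leq n}\varphi(\widetilde Z_t(k))^2\leq16\,\EE\varphi(\widetilde Z_s(n))^2 .
\]
The variable $Z_n^{(1)}$ is non-negative, with mean $\frac12$ and second moment $n+\frac12$. Taking $\varphi(v)=|v|$ proves (b). From $e^{-v}\leq1-v+v^2/2$ for $v\geq0$ we get
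\[
\EE\exp(-\theta\widetilde Z_s(n))\leq\exp\big(\theta^2s(n+\tfrac12)/2\big),\qquad\theta\geq0.
\]
Taking $\varphi(v)=e^{-\theta v/2}$ and optimising over $\theta$ proves (a).

For (c), note that $-s\leq e_t(k)\leq2\max_lZ_l^{(s)}$ for $t\leq s$, and that $(Z_l^{(s)})_l$ is a non-negative martingale with mean $s/2$. Statement (d) follows from (b) if $|z|\leq2n$. If $z>2n$, it follows from Doob's inequality for the martingale $(Z_k^{(s)})_{k\geq z-n-1}$, whose increments have second moment $s$.
\end{proof}

\end{document}
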